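# Multiplicity equivalence is decidable for one-counter automata and for linear grammars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that equivalence of weighted one-counter automata over a computable field is decidable, and is in PSPACE over ℚ. This covers probabilistic and unambiguous one-counter automata. Decidability extends to iterated counters of any depth. The main tool applies to all weighted context-free grammars: a shortest word distinguishing two of them contains no high power of a short word. By a separate argument, we decide multiplicity equivalence of linear grammars in deterministic polynomial time. This also gives a deterministic polynomial-time identity test for noncommutative skew circuits.

## 1. Introduction

Das, De and Kuznetsov [DDK] prove that every recursively enumerable extension of a basic theory of semirings with fixed points is undecidable, provided it is sound for the language model. To cover non-idempotent theories, they manufacture idempotents by unguarded fixed points such as μx(a + μy(x+y)). In the model that counts derivations, this term denotes ∞·a.

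Their argument therefore leaves open the classical question about the counting model, in which multiplicities are finite:

> Given two context-free grammars, does every word have the same number of derivations in both?

This *multiplicity equivalence problem* is a long-standing open problem [BCNSW]. It contains equivalence of unambiguous grammars, and it is interreducible with equivalence of probabilistic pushdown automata [FJKW]. We solve it for the two basic subfamilies of context-free languages, the one-counter and the linear ones. Ordinary language equivalence is undecidable for both [BB]. We do not solve it for arbitrary grammars.

### Previous results

Decidability was known in the following cases:

- an unambiguous grammar against a regular language [Se];
- deterministic pushdown automata [Sé];
- unary alphabets and bounded languages [FJKW, BCNSW];
- weighted visibly pushdown automata [KMOWW];
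- multitape automata [HK], which cover linear grammars with a marked centre.

For one counter, deterministic equivalence is NL-complete [BGJ]. Mathew, Penelle, Saivasan and Sreejith [MPSS] handle weighted automata in which all runs on a word have the same counter value. They state the general weighted and probabilistic cases as open.

I know of no earlier decision procedure for general linear grammars. Their acyclic case is identity testing for noncommutative skew circuits. A deterministic polynomial-time test is known for branching programs [RS], and the skew case is stated as open in [ADMR].

### New results

A *witness* for a nonzero series is a word with nonzero coefficient. Greibach systems are defined in §2. Counter automata are defined in §4; they may have ε-transitions, provided these decrement a counter.

**Theorem 1 (all grammars).** Let f ≠ 0 be given by a Greibach system with m unknowns over any field. If h is a nonempty word and hʳ is a factor of a shortest witness for f, then

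$$r<\rho(m,|h|),\qquad\text{where }\rho(m,a)=15\,m^2a\,3^{ma^2}.$$

**Theorem 2 (counters).**

1. Over any field, a nonzero weighted one-counter automaton with state set Q and d letters has a witness of length $2^{O(|Q|^4+|Q|^2\log d)}$. Equivalence over ℚ is in PSPACE.
2. Equivalence of weighted iterated counter automata over a computable field is decidable. At depth k, the witness length is bounded by a tower of exponentials of height O(k).

**Theorem 3 (linear grammars).** Equivalence of weighted linear grammars over ℚ or a finite field is decidable in deterministic polynomial time. So is white-box identity testing for noncommutative skew circuits over these fields.

**Theorem 4.** Over a computable field, equivalence between a weighted iterated counter automaton and a weighted linear grammar is decidable.

Taking all weights to be 1 gives multiplicity equivalence. For unambiguous automata and grammars, this is language equivalence.

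## 2. Conventions

Let K be a field and Σ an ordered alphabet of d ≥ 2 letters. For f ∈ K⟨⟨Σ⟩⟩, write f(w) for the coefficient of w. Extend this linearly to f(p) for polynomials p. Given matrices Mₓ for x ∈ Σ, write M_w for their product along w.

The *least witness* of f ≠ 0 is the lexicographically least of its shortest witnesses. A homogeneous polynomial p is *led by* a word z if p = z + (a linear combination of lexicographically smaller words). Directly from the definitions:

$$\text{if }uzv\text{ is the least witness and }p\text{ is led by }z,\text{ then }f(upv)=f(uzv)\ne0.\tag{1}$$

A *Greibach system* with m unknowns has the form

$$Y_i=c_i+\sum_{x\in\Sigma}\sum_{j,l=1}^m\gamma_{ixjl}\;x\,Y_jY_l\qquad(1\le i\le m),\tag{2}$$

with coefficients in K. It has a unique solution, by induction on word length. One unknown may be the constant 1. A series is *given by* the system if it is a K-linear combination of the Yᵢ. This is the usual quadratic Greibach normal form for algebraic series.

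Each class we consider is closed under differences, by disjoint union. Equivalence within a class therefore reduces to testing for zero.

## 3. Shortest witnesses contain no high powers

Substituting matrices for letters is a known approach to grammar equivalence [Ma]. Its difficulty is that the required dimension is unknown. We will use matrices of uncontrolled dimension n for the context of hʳ. The dimension will cancel, because both sides of our final inequality are proportional to n².

The first lemma uses a standard device from noncommutative rank theory; see [IQS].

**Lemma 5.** Let (c_{u,v}) be a nonzero, finitely supported family of scalars indexed by pairs of words. Over some extension of K, there are n and n×n matrices Mₓ, Nₓ for which the linear map

$$Z\longmapsto\sum_{u,v}c_{u,v}\,M_uZN_v$$

on n×n matrices is invertible.

*Proof.* Assume K is algebraically closed. Choose n nonzero in K and greater than the lengths of all words involved. Let ζ be a primitive n-th root of unity, and let F = K(α₁,β₁,α₂,β₂) be a rational function field. For i = 1,2, let Dᵢ be the central simple F-algebra of degree n defined by

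$$g_i^n=\alpha_i,\qquad h_i^n=\beta_i,\qquad g_ih_i=\zeta h_ig_i.$$

The algebra D₁ ⊗_F D₂ᵒᵖ is a central localization of a skew polynomial ring in four variables, so it is a domain. Being finite-dimensional, it is a division algebra.

Words of length less than n are linearly independent as functions of n×n matrices: the transition matrices of a path spelling u isolate u. Hence the polynomial map (M,N) ↦ Σ c_{u,v} M_u ⊗ N_v is nonzero.

Since F is infinite, Dᵢ is Zariski dense in $D_i\otimes_F\bar F\cong\mathrm{Mat}_n(\bar F)$. So the map has a nonzero value with all Mₓ ∈ D₁ and all Nₓ ∈ D₂. This value is invertible in D₁ ⊗ D₂ᵒᵖ. After extending scalars, it acts on matrices as the displayed map. ∎

### Proof of Theorem 1

Let w be the shortest witness in question, and put L = |w| and a = |h|. We may assume r ≥ 3. Then w has a factor x₀h^{r−2}x₁, where x₀ and x₁ are letters.

Let J be the largest integer such that some witness of length L has a factor x₀h^Jx₁. Thus J ≥ r−2. By Lemma 5, after enlarging K, we can choose n×n matrices Mₓ, Nₓ such that

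$$\Phi_j(Z)=\sum_{|u|+|v|=L-2-aj}f(ux_0h^jx_1v)\,M_uZN_v$$

is invertible for j = J. Note that Φⱼ = 0 for j > J. We take K algebraically closed.

Let s and t be commuting indeterminates. Define an n²×n² matrix Φ over K[[s,t]] by

$$\Phi(Z)=\sum_{u,j,v}f(ux_0h^jx_1v)\,s^{|u|+|v|}t^{aj}\,M_uZN_v.$$

The *lowest form* of a nonzero element of K[[s,t]] is its homogeneous component of least total degree. We estimate the t-degree of the lowest form of det Φ in two ways.

**Step 1: its exact value.** Every term of Φ has total degree at least L−2. The component of that degree is

$$\sum_{j\le J}s^{L-2-aj}t^{aj}\Phi_j.$$

Since Φ_J is invertible, the determinant of this component is nonzero and has t-degree aJn². Hence

$$\text{the lowest form of }\det\Phi\text{ has }t\text{-degree }aJn^2.\tag{3}$$

**Step 2: a curve independent of n.** Let λₓ be the a×a transition matrices of a cycle spelling h. Then (λ_z)₁₁ is 1 if z ∈ h\*, and 0 otherwise. Let yᵢ be the matrix obtained from Yᵢ by substituting tλₓ for x. Write y for the list of the ma² entries of these matrices, all in K[[t]]. They satisfy

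$$y_i=c_iI+t\sum_{x,j,l}\gamma_{ixjl}\lambda_xy_jy_l.$$

These are ma² scalar equations of degree at most 3 in (t,y). Their Jacobian with respect to y is the identity at t = 0. So the point (0,y(0)) lies on a unique irreducible component Γ of their zero set. This component is a curve, smooth at that point, with local parameter t and local expansion (t,y(t)).

Bézout's inequality [He] bounds the sum of the degrees of all components by the product of the degrees of the equations. Thus $\deg\Gamma\le3^{ma^2}$. Intersecting Γ with a hypersurface gives the following fact.

(∗) If a polynomial over K of degree at most e in (t,y) has a nonzero value in K[[t]], then that value has order at most $e\,3^{ma^2}$.

Let 𝒫ₑ ⊂ K[[s,t]] consist of the values of polynomials of degree at most e in (t,y) with coefficients in K[[s]]. We claim that

$$\text{the lowest form of a nonzero }P\in\mathcal P_e\text{ has }t\text{-degree at most }e\,3^{ma^2}.\tag{4}$$

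Write P = Σ sⁱPᵢ(t), and take the least i with Pᵢ ≠ 0. By (∗), its order ν is at most $e\,3^{ma^2}$. Any monomial $s^{i'}t^{\nu'}$ of the lowest form has i′ ≥ i and i′+ν′ ≤ i+ν. Hence ν′ ≤ ν, which proves (4).

**Step 3: a determinantal expression.** For column vectors β, β′ ∈ Kⁿ, substitute

$$x\longmapsto\begin{pmatrix}sM_x&[x=x_0]\,\beta e_1^{T}&0\\0&t\lambda_x&[x=x_1]\,e_1\beta'^{T}\\0&0&sN_x\end{pmatrix},$$

where brackets denote indicators. The entries of the image of a word z have order at least |z|−2. So the substitution extends to a ring homomorphism on series. We denote blocks by superscripts. Expanding products shows that

$$f^{13}=\Phi(\beta\beta'^T).$$

The blocks $Y_i^{11}$ and $Y_i^{33}$ have entries in K[[s]], and $Y_i^{22}=y_i$. The other nonzero blocks are determined by (2), using

$$\begin{aligned}
(xY_jY_l)^{12}&=x^{11}Y_j^{11}Y_l^{12}+x^{11}Y_j^{12}Y_l^{22}+x^{12}Y_j^{22}Y_l^{22},\\
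(xY_jY_l)^{23}&=x^{22}Y_j^{22}Y_l^{23}+x^{22}Y_j^{23}Y_l^{33}+x^{23}Y_j^{33}Y_l^{33},\\
(xY_jY_l)^{13}&=x^{11}Y_j^{11}Y_l^{13}+x^{11}Y_j^{13}Y_l^{33}\\
&\quad+x^{11}Y_j^{12}Y_l^{23}+x^{12}Y_j^{22}Y_l^{23}+x^{12}Y_j^{23}Y_l^{33}.
\end{aligned}$$

Let U list β and the entries of all $Y_i^{12}$. Let V list the entries of all $Y_i^{23}$. These vectors have lengths (ma+1)n and man. The first two identities give

$$A_1U=B_1\beta,\qquad A_2V=B_2\beta'.$$

The four matrices here are independent of β and β′, and have entries in 𝒫₂. Both A₁ and A₂ are congruent to the identity modulo (s,t).

The third identity gives a linear system for the blocks $Y_i^{13}$. Its matrix has entries in K[[s]] and is the identity modulo s, so its inverse also has entries in K[[s]]. Its right side is bilinear in U and V, with coefficients in 𝒫₁. Therefore f¹³ = C(U⊗V) for a matrix C over 𝒫₁ that is independent of β and β′. The matrices ββ′ᵀ span all n×n matrices, so

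$$\Phi=CA^{-1}B,\qquad A=A_1\otimes A_2,\quad B=B_1\otimes B_2.$$

By the Schur complement formula,

$$P:=\det\begin{pmatrix}A&B\\C&0\end{pmatrix}=\pm\det A\,\det\Phi.$$

This block matrix has entries in 𝒫₄ and size (ma(ma+1)+1)n² ≤ 3m²a²n². Hence P ∈ 𝒫ₑ for e = 12m²a²n².

**Step 4: comparison.** The constant term of det A is 1. So P and det Φ have the same lowest form up to sign. By (3) and (4),

$$aJn^2\le12m^2a^2n^2\,3^{ma^2}.$$

Cancelling an² gives r ≤ J+2 < ρ(m,a). ∎

## 4. Counter automata

An *iterated counter automaton of depth k* is a pushdown automaton whose stack always has the form

$$k^{n_k}\cdots2^{n_2}1^{n_1}0,$$

with the top on the left. Its configurations are the tuples (q,n₁,…,n_k) ∈ Q×ℕᵏ.

Each transition has a weight in K, and depends on the state and the top symbol j. A transition that reads a letter does one of three things:

- it leaves the stack unchanged;
- it pops j, provided j ≥ 1;
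- it pushes a symbol j′ ≥ max(j,1).

An ε-transition must pop a symbol j ≥ 1.

Runs start and end with all counters zero, and states carry initial and final weights. The weight of a run is the product of its weights. The automaton's series f assigns to w the sum of the weights of the finitely many runs on w.

Depth 1 gives one-counter automata with zero tests. Acceptance at arbitrary counter values is included, since ε-transitions to a fresh state can empty the stack.

The usual triple construction gives a Greibach system for f. The unknowns are:

- the constant 1;
- for j ≥ 1, the series [p,j,q] of runs that start in state p with top symbol j and end by removing that occurrence of j, entering q;
- the series [p] of accepting runs from state p with all counters zero.

Decomposing a run at its first transition gives equations of the form (2). Thus we may take m = k|Q|²+|Q|+1. Any larger m also works below.

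We will construct polynomials that annihilate the automaton. We then show that every long word without high powers contains a word leading one of them.

### 4.1 Identities of the transition operators

Index matrices by configurations, and let them act on row vectors. Let Sₓ be the matrix of x-transitions and E the matrix of ε-transitions. Put E\* = Σ_{i≥0} Eⁱ and Tₓ = E\*Sₓ. These matrices have finitely many nonzero entries in each row. There are a finitely supported row α and a column ω with

$$f(w)=\alpha T_w\omega.$$

Extend T_w linearly to T_p for polynomials p.

For ℓ ≥ 0, we define spaces $\mathcal A_j^\ell$ of matrices indexed by ℕʲ. Put $\mathcal A_0^\ell=K$. For j ≥ 1, regard a matrix as a block matrix indexed by the counter nⱼ. Given $g=\sum_{i\le\ell}g_iz^i\in K((z^{-1}))$, let τ(g) have (n,n′) block $g_{n'-n}I$.

The space $\mathcal A_j^\ell$ consists of the matrices τ(g)+F, where g is as above, all blocks of F lie in $\mathcal A_{j-1}^\ell$, and the block columns of F with index greater than ℓ vanish. The matrix determines g, which we call its *symbol*. Every block of the matrix lies in $\mathcal A_{j-1}^\ell$.

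**Lemma 6.** We have $\mathcal A_j^\ell\mathcal A_j^{\ell'}\subseteq\mathcal A_j^{\ell+\ell'}$, and symbols multiply. Each Tₓ is a Q×Q matrix over $\mathcal A_k^1$.

*Proof.* Induct on j. The (n,n′) block of τ(g)τ(g′)−τ(gg′) is

$$-\sum_{i<0}g_{i-n}\,g'_{n'-i}\,I,$$

which vanishes for n′ ≥ ℓ′. The products Fτ(g′), τ(g)F′ and FF′ have no nonzero block columns beyond ℓ+ℓ′. Their blocks are finite sums of elements of $\mathcal A_{j-1}^{\ell+\ell'}$. This proves the first sentence.

For the second, we show by induction on k that Sₓ is a matrix over $\mathcal A_k^1$ and E\* is a matrix over $\mathcal A_k^0$.

On rows with n_k ≥ 1, the matrix Sₓ changes n_k by −1, 0 or 1, with weights independent of all counters. Block row 0 has just two possibly nonzero blocks. Its (0,0) block is a transition matrix of depth k−1. Its (0,1) block is diagonal in the lower counters, with weights depending only on the top symbol. Such diagonal matrices lie in $\mathcal A_{k-1}^0$, again by induction.

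Let C be the Q×Q matrix of ε-transitions popping k. The (n,n′) block of E\* is $C^{n-n'}$ for 1 ≤ n′ ≤ n, and zero for n′ > n. Its (n,0) block is Cⁿ times the matrix E\* of depth k−1. Both matrices therefore have the required form. ∎

Let

$$\mathrm{St}_n(X_1,\dots,X_n)=\sum_{\pi\in S_n}\operatorname{sgn}(\pi)\,X_{\pi(1)}\cdots X_{\pi(n)}.$$

The Amitsur–Levitzki theorem [AL] says that Stₙ vanishes on N×N matrices over a commutative ring whenever n ≥ 2N.

We define homogeneous polynomials of *levels* 0,…,k+1. The polynomial of level 0 is 1. If p has level i ≤ k and degree ℓ, then each polynomial

$$q=p\cdot\mathrm{St}_n(w_1p,\dots,w_np),\qquad n\ge2|Q|(\ell+1)^i,\tag{5}$$

with nonempty words w₁,…,wₙ, has level i+1.

**Lemma 7.** If p has level i ≤ k, then in every nonzero column of T_p the i highest counters n_k,…,n_{k−i+1} are at most deg p. If p has level k+1, then T_p = 0.

*Proof.* The statement for level 0 is vacuous. Assume it for p, and let q be as in (5). Let e be the diagonal projection onto the configurations whose i highest counters are at most ℓ. Then T_p = T_p e, so

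$$T_q=T_p\,\mathrm{St}_n(B_1,\dots,B_n),\qquad B_j=eT_{w_jp}e.$$

Put N = |Q|(ℓ+1)ⁱ. Each Bⱼ is an N×N matrix over $\mathcal A_{k-i}^{|w_j|+\ell}$.

If i = k, the entries are scalars, and Amitsur–Levitzki gives T_q = 0.

If i < k, apply Amitsur–Levitzki to the matrices of symbols. Every entry of Stₙ(B₁,…,Bₙ) then has symbol zero and lies in $\mathcal A_{k-i}^{\deg q}$. Its nonzero columns therefore have n_{k−i} ≤ deg q. The higher counters are bounded by the final factor e. ∎

### 4.2 Words without high powers

Call a word *tame* if it has no factor $h^{\rho(m,|h|)}$ with h nonempty. Factors of tame words are tame. By Theorem 1, the least witness of f is tame.

The next two lemmas adapt the Morse–Hedlund periodicity argument and Shirshov's argument on decreasing factors [Sh]. Put

$$\Lambda(n)=n^2d^{n^2}\bigl(\rho(m,n)+2\bigr).$$

**Lemma 8.** In a tame word of length Λ(n), there are n disjoint intervals and n distinct words of length n such that each of these words occurs in each interval.

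*Proof.* Cut the word into $nd^{n^2}$ intervals of length Z = n(ρ(m,n)+2). We claim that each interval z has at least n distinct factors of length n. Given the claim, choose an n-tuple of such factors in each interval. There are at most $d^{n^2}$ tuples, so some tuple is chosen n times.

Suppose the claim fails for z. Let π(j) count the distinct factors of length j starting at positions 1,…,Z−n+1. Then 1 = π(0) ≤ … ≤ π(n) < n, so π(j) = π(j+1) for some j < n.

At these positions, the factor of length j determines the following letter. It therefore determines the next factor of length j. Two of the first n+1 such factors coincide. So z has a factor of length at least Z−2n+2 > nρ(m,n) with a period at most n. This contradicts tameness. ∎

Define ℓ₀ = 0 and, for 0 ≤ i ≤ k,

$$\ell_{i+1}=\Lambda\Bigl(\bigl(2|Q|(\ell_i+1)^i+1\bigr)\,d^{\ell_i}\Bigr).$$

**Lemma 9.** Every tame word of length ℓᵢ has a factor that leads a polynomial of level i.

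*Proof.* For i = 0, take the empty factor. For the inductive step, put n = 2|Q|(ℓᵢ+1)ⁱ and $n'=(n+1)d^{\ell_i}$. Note that n′ ≥ ℓᵢ. Apply Lemma 8 with parameter n′.

At least n of the resulting words share their first ℓᵢ letters. By induction, this common prefix contains a word z leading a polynomial p of level i. Delete the letters before that occurrence of z. We obtain distinct words z₁ > … > zₙ of equal length. All begin with z, and all occur in every interval.

Choose an occurrence of zⱼ in the j-th interval, and an occurrence of z in interval n+1. These delimit a factor

$$b_1\cdots b_nz,\qquad b_j=zw_j,$$

in which bⱼ begins with zⱼ. The words wⱼ are nonempty.

Form q by (5). Up to sign, its term indexed by π is led by $b_{\pi(1)}\cdots b_{\pi(n)}z$. If π is not the identity, its first moved index j satisfies π(j) > j. That word is then smaller than b₁⋯bₙz. Hence b₁⋯bₙz leads q. ∎

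### 4.3 Proof of Theorem 2

Let f ≠ 0, and let w be its least witness.

**Arbitrary depth.** Suppose |w| ≥ ℓ_{k+1}. By Lemma 9, we can write w = uzv, where z leads a polynomial q of level k+1. By (1), f(uqv) ≠ 0. This contradicts T_q = 0.

Hence |w| < ℓ_{k+1}, and zeroness is decided by evaluating finitely many words. Each step of the recursion for ℓᵢ adds a bounded number of exponentials. This proves part 2.

**Depth one.** Here $\ell_1=\Lambda(2|Q|+1)=2^{O(|Q|^4+|Q|^2\log d)}$. Put N = |Q|(ℓ₁+1) and L = (N+1)ℓ₁. Suppose |w| ≥ L. By Lemma 9,

$$w=u_1z_1\cdots u_{N+1}z_{N+1}v,$$

where each zⱼ leads a polynomial pⱼ of level 1. Put Pⱼ = u₁p₁⋯uⱼpⱼ and P = P_{N+1}v. Since w leads P, we have f(P) ≠ 0.

By Lemma 7, the N+1 vectors $\alpha T_{P_j}$ are supported on the N configurations with counter at most ℓ₁. So for some j,

$$\alpha T_{P_j}=\sum_{i<j}c_i\,\alpha T_{P_i}.$$

Write P = PⱼP′. Then f(P) = Σ_{i<j} cᵢ f(PᵢP′). Each PᵢP′ has degree less than |w|, so the sum is zero. This contradiction proves |w| < L.

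Over ℚ, it follows that f = 0 exactly when the following number vanishes:

$$\sum_{|w|<L}f(w)^2=\sum_{j<L}(\alpha\otimes\alpha)\Bigl(\sum_xT_x\otimes T_x\Bigr)^j(\omega\otimes\omega).$$

We may truncate all matrices to counter values at most L. They then have exponential size, and E\* = Σ_{i≤L} Eⁱ. Iterated sums and products of rational matrices are computable in uniform NC, hence in polylogarithmic space [Co]. On these exponential-size inputs, whose entries can be generated on demand, this takes polynomial space. ∎

## 5. Linear grammars

A grammar is *linear* if each right side contains at most one nonterminal. As usual, we exclude cycles of unit rules, so that multiplicities are finite. Splitting long rules and eliminating unit rules gives, in polynomial time, a system

$$Y=c+\sum_{x\in\Sigma}\bigl(A_x\,xY+B_x\,Yx\bigr),\qquad f=\gamma^TY.\tag{6}$$

Here Y is a column of m series, and c, γ, Aₓ, Bₓ have entries in K.

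A noncommutative circuit is *skew* if every product gate has an input that is a variable or a constant. Such a circuit is an acyclic weighted linear grammar. So it suffices to test (6) for zero.

We will write the left quotients of f as linear expressions in Y, and then replace Y by arbitrary unknown series. After few enough quotients to keep the system small, the existence of any solution with the correct constant term will imply f = 0.

### 5.1 Formal quotients

Define (∂ₓg)(w) = g(xw). Then ∂ₓ(gh) = (∂ₓg)h + g(ε)∂ₓh. From (6),

$$\partial_xY=A_xY+B_xc+\sum_zB_z(\partial_xY)z.$$

Let Z = (Y−c)ᵀ, a row with zero constant term. Put $G=(I-\sum_zB_z^Tz)^{-1}$. Transposing and solving gives

$$\partial_xZ=ZP_x+r_x,\qquad P_x=A_x^TG,\quad r_x=c^T(A_x+B_x)^TG.\tag{7}$$

For each word u, define a column a_u of rational series and a rational series b_u by

$$a_\varepsilon=\gamma,\quad b_\varepsilon=\gamma^Tc,\qquad a_{ux}=P_xa_u,\quad b_{ux}=r_xa_u+\partial_xb_u.$$

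By induction, using (7),

$$(Za_u+b_u)(w)=f(uw).\tag{8}$$

In particular, b_u(ε) = f(u).

Let g_u be the column formed by a_u followed by b_u. For a finite set U of words, put

$$\mathrm{Sol}(U)=\{\sigma\in K\langle\!\langle\Sigma\rangle\!\rangle^{1\times(m+1)}:\ \sigma g_u=0\text{ for all }u\in U\}.$$

This is a left module over the ring of series. Let V(U) ⊆ K^{m+1} be the space of constant terms of its elements.

**Lemma 10.** If U ⊆ U′ and V(U) = V(U′), then Sol(U) = Sol(U′).

*Proof.* Given σ ∈ Sol(U), choose σ′ ∈ Sol(U′) with the same constant term. Write σ−σ′ = Σₓ xσₓ. Comparing first letters shows that every σₓ lies in Sol(U).

For u ∈ U′, we have σg_u = Σₓ x(σₓg_u). By induction on n, all series σg_u with σ ∈ Sol(U) therefore have order at least n. So they all vanish. ∎

Start with U = {ε}. While there are u ∈ U and x ∈ Σ with V(U∪{ux}) ≠ V(U), add ux to U. Each addition lowers dim V(U), so there are at most m+1 additions. By Lemma 10, the final set U satisfies

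$$\sigma g_{ux}=0\qquad\text{for all }\sigma\in\mathrm{Sol}(U),\ u\in U,\ x\in\Sigma.\tag{9}$$

**Lemma 11.** For this set U, we have f = 0 if and only if (0,…,0,1) ∈ V(U).

*Proof.* If f = 0, then (Z,1) ∈ Sol(U) by (8).

Conversely, take a solution with constant term (0,…,0,1). Multiply it on the left by the inverse of its last entry. This gives (η,1) ∈ Sol(U) with η(ε) = 0.

Let H be the set of rows ζ of m series with ζa_u = 0 for all u ∈ U. Applying (9) to (ζ,0) shows that HPₓ ⊆ H. Every a_u is a product of matrices Pₓ applied to a_ε, and ε ∈ U. Hence H annihilates a_u for every word u.

Put ζₓ = ∂ₓη − ηPₓ − rₓ. For every word u,

$$\partial_x(\eta a_u+b_u)=\zeta_xa_u+(\eta a_{ux}+b_{ux}).\tag{10}$$

For u ∈ U, both parenthesized expressions vanish, the second by (9). So ζₓ ∈ H, and therefore ζₓa_u = 0 for all words u.

Induction using (10) now gives ηa_u + b_u = 0 for all u. Taking constant terms gives f(u) = b_u(ε) = 0. ∎

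### 5.2 Computing V(U)

The procedure considers O(m) words at a time, each of length O(m). For linear representations of rational series, dimensions add under sums and products, and do not grow under ∂ₓ. So a_u has a representation of dimension O(m²), and b_u has one of dimension O(m³).

The matrix with columns g_u, for u ∈ U, can therefore be written as

$$C\Bigl(I-\sum_xN_xx\Bigr)^{-1}C',$$

where C, C′, Nₓ are scalar matrices and the Nₓ have size n = O(m⁴). Constructing them takes polynomially many field operations.

For a row σ of series, put ξ = σC(I−ΣNₓx)⁻¹. Its coefficients satisfy

$$\xi(\varepsilon)=\sigma(\varepsilon)C,\qquad\xi(wx)=\xi(w)N_x+\sigma(wx)C.\tag{11}$$

Moreover, σ ∈ Sol(U) exactly when ξ(w)C′ = 0 for all w.

We use the controlled invariant subspace iteration from linear control theory [Wo]:

$$W_0=\{v:vC'=0\},\qquad W_{i+1}=\{v\in W_i:\ vN_x\in W_i+K^{m+1}C\text{ for all }x\}.$$

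This decreasing chain is constant from index n onwards. We claim that

$$V(U)=\{v\in K^{m+1}:vC\in W_n\}.\tag{12}$$

Suppose first that ξ(w)C′ = 0 for all |w| ≤ n. By (11) and induction on i, we have ξ(w) ∈ Wᵢ whenever |w|+i ≤ n. Hence σ(ε)C ∈ Wₙ. This proves one inclusion.

Conversely, suppose vC ∈ Wₙ = W_{n+1}. Set σ(ε) = v. By (11), we can choose the coefficients σ(wx) recursively so that every ξ(w) lies in Wₙ. Then σ ∈ Sol(U), which proves (12).

### 5.3 Proof of Theorem 3

Lemma 11 and (12) decide zeroness with polynomially many field operations, over any field. This settles finite fields. Over ℚ we must also control the sizes of the numbers.

First, a nonzero f has a witness of length at most L = m+1+n = O(m⁴), where n is the dimension used for the final set U. Indeed, the words of U have length at most m+1. If f vanishes up to length L, then (8) shows that σ = (Z,1) satisfies ξ(w)C′ = 0 for all |w| ≤ n. The proof of (12) then gives (0,…,0,1) ∈ V(U). So f = 0 by Lemma 11.

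Now clear denominators in (6) by scaling c, γ and the letters. This preserves zeroness. The coefficients of f on words of length at most L become integers of absolute value less than 2ᵇ, for a computable b polynomial in the input size. A nonzero such integer is nonzero modulo one of the first b primes.

Thus f = 0 exactly when its reductions modulo these b primes all vanish. Running the finite-field algorithm for each prime takes polynomial time. ∎

## 6. Comparing the two classes

*Proof of Theorem 4.* Let g be given by an automaton of depth k, and h by a linear system (6). The equations

$$Z=\sum_xx(ZP_x+r_x),\qquad G=I+\sum_xxB_x^TG$$

form a Greibach system in the entries of Z and G and the constant 1. So f = g−h is given by a Greibach system. Define tameness and ℓ = ℓ_{k+1} using the number of unknowns in this system.

We claim that g = h if and only if both of the following hold:

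1. The series g and h agree on all words of length less than ℓ.
2. For every polynomial q of level k+1 and degree at most ℓ, we have h(uqv) = 0 for all words u and v.

Lemma 7 gives g(uqv) = 0, so both conditions are necessary. Conversely, suppose they hold and f ≠ 0. The least witness of f is tame and has length at least ℓ. Lemma 9 and (1) then give f(uqv) ≠ 0 for some such q and some u, v. This contradicts condition 2.

There are finitely many polynomials q to consider, and we can list them. For each, take an acyclic weighted automaton computing q, with transition matrices λₓ, a single source o and a single sink o′. With a new letter #, substitute

$$x\longmapsto x(e_{oo}+e_{o'o'})+\#\,\lambda_x,$$

where the e's are matrix units. The entries of the resulting matrices Yᵢ again satisfy a system of the form (6). The (o,o′) entry of h becomes

$$\sum_{u,v}h(uqv)\;u\,\#^{\deg q}\,v.$$

Section 5 decides whether this series is zero. Hence both conditions are decidable. ∎

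## 7. What remains open

Theorem 1 holds for every context-free grammar. The restriction to counters enters only in §4.1. With an unrestricted stack, the transition operators can generate a free algebra, and then no annihilating polynomial exists. Multiplicity equivalence of arbitrary grammars, and equivalence of arbitrary unambiguous grammars, remain open.
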